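\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\Dt}{\mathsf{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\TV}{TV}

\title[Universality \& inadmissibility of the vanishing viscosity limit]{Universality \& inadmissibility of the vanishing viscosity limit of the 3D Navier--Stokes equations with vanishing forces}
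\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all vanishing viscosity limits of smooth solutions of the Navier--Stokes equations on $\T^3$, together with their dissipation measures, when the initial data converge in $L^2$ and the forces converge in $L^1_tL^2_x$. With forces tending to zero, a weak solution of the Euler equations is (a) a weak limit if and only if its energy never exceeds the initial energy, and (b) a strong limit if and only if its energy is also non-increasing. In particular, every dissipative solution produced by convex integration is a strong limit of smooth flows whose viscous dissipation accounts for its loss of energy. We also deduce that the forced three-dimensional Euler equations have a unique solution on $[0,T]$, selected by viscosity, for generic data in this topology.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
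\tableofcontents

\section{Introduction}

\subsection{Background}
Fix $T>0$. On $\T^3\times[0,T]$, where $\T=\R/\mathbb Z$, consider the Navier--Stokes equations
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=f,\qquad \dv u=0.\tag{$\nu$-NS}
\end{equation}
For $\nu=0$ these are the Euler equations. Their weak solutions are far from unique, and their energy can fall or rise at will \cite{Sch,Shn,DLS09,DLS10,Is18,BDSV}. The natural hope is that only a few of them are limits of viscous flows, and that those few obey the second law of thermodynamics.

Huysmans and Titi \cite{HT} showed that the analogous hope fails for a passive scalar. The vanishing viscosity limit can be non-unique, and it can lose its energy without any anomalous dissipation and later recover it. They asked what happens for the fluid itself. Must a limit satisfy the local energy inequality? Is its loss of energy always due to viscous dissipation? Do the wild solutions of the Euler equations arise from strong solutions of \eqref{NS}?

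We answer these questions when the data converge in the topology of the energy estimate,
\begin{equation}\label{eq:data}
u_n(0)\to u_0\ \text{ in }L^2,\qquad f_n\to f\ \text{ in }L^1_tL^2_x.
\end{equation}
This is the setting in which Kato \cite{Kato} studied the inviscid limit. The main case is $f=0$. The forces then do no work in the limit, and they cannot move the limit away from a smooth Euler solution (Proposition \ref{prop:ws}).

\subsection{Main results}
Precise definitions are in Section \ref{sec:not}. A \emph{vanishing viscosity sequence} consists of smooth solutions of \eqref{NS} with $\nu_n\to0$ and \eqref{eq:data}. Its limit is a pair $(u,\mu)$, where $u$ is the weak limit of $u_n$ and $\mu$ is that of $\nu_n|\nabla u_n|^2$. Every limit is a \emph{subsolution}: there is a measure-valued stress $R\ge0$ such that
\begin{gather}
\partial_tu+\dv(u\otimes u+R)+\nabla p=f,\qquad u(0)=u_0,\label{eq:sub}\\
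\tfrac12\|u(t)\|^2+\tfrac12\tr R(t)(\T^3)+\mu(\T^3\times(0,t))\le\tfrac12\|u_0\|^2+\int_0^t(f,u)\quad\text{for a.e. }t.\label{eq:budget}
\end{gather}
Our main theorem says that there is no other constraint.

\begin{theorem}[Universality]\label{thm:main}
Let $u_0\in L^2$ and $f\in L^1_tL^2_x$ be divergence-free. A pair $(u,\mu)$ is the limit of a vanishing viscosity sequence for $(u_0,f)$ if and only if it is a subsolution.
\end{theorem}

For exact solutions, three standard energy conditions correspond to three modes of convergence.

\begin{theorem}[Dissipative and inadmissible limits]\label{thm:wild}
Let $u$ be a weak solution of the Euler equations with $f=0$ and $u(0)=u_0$, and consider vanishing viscosity sequences for $(u_0,0)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Some sequence converges weakly to $u$ if and only if $\|u(t)\|\le\|u_0\|$ for all $t$. One may then take $\mu=0$.
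\item Some sequence converges to $u$ in $L^2_{t,x}$ if and only if, in addition, $\|u(t)\|$ agrees a.e.\ with a non-increasing function. One may then take for $\mu$ any non-negative measure with time marginal $-\frac{d}{dt}\frac12\|u\|^2$.
\item If $u$ is continuous, some sequence converges to $u$ in $L^3_{t,x}$ if and only if the local energy inequality holds:
\begin{equation}\label{eq:lei}
D(u):=-\partial_t\tfrac12|u|^2-\dv\big((\tfrac12|u|^2+p)u\big)\ge0 .
\end{equation}
In that case $\mu=D(u)$.
\end{enumerate}
\end{theorem}

For every $\beta<\frac13$ and every smooth $E>0$ there is a weak solution in $C^\beta(\T^3\times[0,T])$ with $\|u(t)\|^2=E(t)$, by \cite[Theorem 1.1]{BDSV}. If $E$ decreases, then by (b) this solution is a strong limit of smooth flows with anomalous dissipation. If $E$ falls and then rises back to $E(0)$, it violates \eqref{eq:lei}, and by (a) it is still a limit. Part (c) applies to the solutions of \cite{Is22,DLK}.

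The construction also works at $\nu=0$, and there it has a positive consequence.

\begin{theorem}[Generic selection]\label{thm:generic}
In the space of divergence-free data $(u_0,f)\in L^2\times L^1_tL^2_x$, those for which the Euler equations have a smooth solution on $\T^3\times[0,T]$ are dense. For a dense $G_\delta$ set of data there is exactly one subsolution. It has $\mu=0$, and $u$ is a weak solution in $C_tL^2_x$ satisfying the energy equality. All Leray--Hopf solutions with $\nu_n\to0$ and \eqref{eq:data} converge to $u$ in $C_tL^2_x$.
\end{theorem}

Finally, the data can be made independent of the viscosity, at the price of a small error. We measure the distance between pairs by $\|u-u'\|_{L^2_{t,x}}+d_*(\mu,\mu')$, where $d_*$ is a complete metric for vague convergence.

\begin{theorem}[Non-unique limits for fixed data]\label{thm:fixed}
Let $z_1,\dots,z_N$ be subsolutions for $(u_0,f)$, and let $\eps>0$. There are data $(a,g)$ with $a$ smooth and $\|a-u_0\|+\|g-f\|_{L^1_tL^2_x}<\eps$, and pairs $\tilde z_i$ within $\eps$ of $z_i$, with the following property. For each $i$ there is a sequence $\nu_n\to0$ along which all Leray--Hopf solutions with the data $(a,g)$ converge to $\tilde z_i$.
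\end{theorem}

\subsection{Previous work on anomalous dissipation}
Bru\`e and De Lellis \cite{BDL} obtained anomalous dissipation for smooth solutions of \eqref{NS} with viscosity-dependent forces, by embedding a passive scalar in a $2\frac12$-dimensional flow. Later examples reach the Onsager threshold \cite{BCCDS,CP}, and Cheskidov \cite{Ch} separated the loss of energy in the limit from the viscous dissipation. These works construct particular flows, and their limits are driven by non-zero forces. Here the limit is arbitrary and may be unforced. On the other hand, the $2\frac12$-dimensional examples control the forces in stronger norms than \eqref{eq:data}. For passive scalars see \cite{CCS,AV}. The necessity of \eqref{eq:lei} for $L^3$ limits is due to Duchon and Robert \cite{DR}, and Theorem \ref{thm:wild}(c) is a converse.

\subsection{Previous work on non-uniqueness}
Buckmaster and Vicol \cite{BV} proved that H\"older continuous Euler solutions are strong limits of unforced weak solutions of \eqref{NS}. Those solutions are not known to be of Leray--Hopf type, and satisfy no energy inequality in general. The easy half of Theorem \ref{thm:main} goes back to DiPerna and Majda \cite{DM}. Sz\'ekelyhidi and Wiedemann \cite{SW} showed that measure-valued solutions are generated by weak Euler solutions. Non-uniqueness at fixed viscosity \cite{ABC,HQSZ} is a different phenomenon and is not used here. In two dimensions, where smooth solutions are global, generic well-posedness was studied by Lions \cite{Li} and Galeati \cite{Ga}. We use the same Baire category argument, and the new ingredient in Theorem \ref{thm:generic} is the density statement.

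\subsection{Further comments}
The forces $f_n$ tend to zero when $f=0$, but they are not zero. We therefore do not settle the questions of \cite{HT} for exactly unforced flows. Some perturbation of the data is necessary in Theorem \ref{thm:main}. For example, the flat vortex sheet has infinitely many dissipative continuations \cite{Sz}, while its unperturbed viscous solutions converge to the stationary one \cite{BTW}.

The difficulty is that a small force cannot pay for the oscillations used in convex integration. Their energy has to be drawn from the flow, stored, and returned. We store it in rapidly oscillating shear flows. The key fact, Proposition \ref{prop:shear}, is that any two mean-zero shear flows of equal energy can be joined with an arbitrarily small force, given enough time. At high frequency that time is negligible. The oscillations can thus be reset as often as we like, and this lets us prescribe their stress, energy flux and dissipation.

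To prove the key fact we insert thin jets, wound so many times around the torus that they have almost no energy. The shear unwinds them and gives them some of its own energy. At the moment when they are straight we rearrange them, so that the other component of the shear winds them up again and takes that energy.

Several ingredients are borrowed. The amplification is the Orr mechanism \cite{Orr}. The description of the jets by material lanes is in the spirit of Brenier \cite{Br}. The rearrangement uses the rotating square of Depauw \cite{De}, as does \cite{HT}. Expansions with oscillations of order one appear in \cite{MPP,Che}. The preliminary step in Proposition \ref{prop:suff} is a standard one with concentrated building blocks \cite{BV,MS,CL}. The proof of Theorem \ref{thm:fixed} adapts the alternating choice of viscosities and weakly small perturbations in \cite{HT}.

\subsection{Outline of paper}
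Sections \ref{sec:not} and \ref{sec:back} contain definitions and known results. Section \ref{sec:shear} shows how to pass from one shear flow to another. Section \ref{sec:vv} proves Theorem \ref{thm:main}. Theorems \ref{thm:generic} and \ref{thm:fixed} are proved in Section \ref{sec:nonu}, and Theorem \ref{thm:wild} in Section \ref{sec:inad}.

\section{Notation and definitions}\label{sec:not}

Let $H$ be the space of divergence-free fields in $L^2(\T^3)$, and $\PP$ the orthogonal projection onto $H$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product in space. \emph{Data} are elements of $H\times L^1(0,T;H)$. The space $C_w$ consists of the weakly continuous maps $[0,T]\to H$, with weak convergence uniform in time. Brackets $\av{\cdot}$ denote the average over an auxiliary periodic variable.

\begin{definition}[Vanishing viscosity sequence]
This is a sequence of solutions $u_n\in C^\infty(\T^3\times[0,T])$ of \eqref{NS}, with positive viscosities $\nu_n\to0$ and smooth divergence-free forces $f_n$, satisfying \eqref{eq:data}. Solutions \emph{converge to $(u,\mu)$} if $u_n\to u$ in $C_w$ and $\nu_n|\nabla u_n|^2\to\mu$ vaguely on $\T^3\times(0,T)$.
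\end{definition}

\begin{definition}[Subsolution]
Let $u\in C_w$, and let $\mu\ge0$ be a finite measure on $\T^3\times(0,T)$. The pair $(u,\mu)$ is a \emph{subsolution} if \eqref{eq:sub} and \eqref{eq:budget} hold for some weakly measurable family $R(t)$ of measures with values in the non-negative symmetric matrices. It is a subsolution \emph{with excess} $\gamma\ge0$ if this is true after adding $\gamma$ to the right side of \eqref{eq:budget}. A \emph{weak solution} is a field $u\in C_w$ satisfying \eqref{eq:sub} with $R=0$.
\end{definition}

\begin{definition}[Paths and cost]
A \emph{path} is a divergence-free field which is smooth on each of finitely many consecutive closed time intervals, and may jump between them. Its \emph{$(\nu,f)$-cost} is
\[
\int\big\|\PP(\partial_tu+u\cdot\nabla u-\nu\Delta u)-f\big\|\,dt+\sum_{\text{jumps}}\|u(t+)-u(t-)\| .
\]
Its \emph{cost} is its $(0,0)$-cost.
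\end{definition}

\begin{remark}\label{rem:jump}
Mollify a path in time. A jump contributes at most its norm to $\int\|\partial_tu\|\,dt$, and all other terms converge boundedly almost everywhere. So a path of $(\nu,f)$-cost less than $\eps$ gives a smooth solution of \eqref{NS} whose force is within $\eps$ of $f$ in $L^1_tL^2_x$.
\end{remark}

\begin{definition}[Phases and waves]\label{def:wave}
Let $\Phi=(\phi_1,\dots,\phi_m)$, $m\le3$, be smooth $\T$-valued functions on $\T^3$, or on an open subset, with linearly independent gradients. Put $\tn=\sum_i\nabla\phi_i(x)\,\partial_{\xi_i}$. An \emph{amplitude} for the \emph{phases} $\Phi$ is a smooth field $U(x,\xi)$, $\xi\in\T^m$, with $\av{U}=0$ and $\tn\cdot U=0$. Then $U=\tn\times\Psi$ with $\Psi=-(\tn\cdot\tn)^{-1}\tn\times U$. For $\lambda\in\mathbb N$ the associated divergence-free \emph{wave} is
\[
[U]_\lambda=\lambda^{-1}\curl\big(\Psi(x,\lambda\Phi(x))\big)=(U+\lambda^{-1}\curl_x\Psi)(x,\lambda\Phi(x)).
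\]
When $m=1$ we write $\theta$ for $\xi$, and the last condition on $U$ reads $U\cdot\nabla\phi=0$. A phase is \emph{transported} by $v$ if $\partial_t\phi+v\cdot\nabla\phi=0$.
\end{definition}

We use throughout that $\int F(x,\lambda\Phi(x))\,dx\to\int\av{F}\,dx$ as $\lambda\to\infty$, for continuous $F$.

\section{Necessary background}\label{sec:back}

\begin{proposition}[Compactness, cf.\ \cite{DM}]\label{prop:nec}
Leray--Hopf solutions with $\nu_n\to0$ and \eqref{eq:data} have a convergent subsequence, and every limit is a subsolution.
\end{proposition}
\begin{proof}
The energy inequality bounds $u_n$ in $L^\infty_tL^2_x$ and $\nu_n|\nabla u_n|^2$ in $L^1$. The equation gives equicontinuity in $H^{-3}$. Along a subsequence, $u_n$ converges to some $(u,\mu)$ and $u_n\otimes u_n$ converges to $u\otimes u+R$, where $R\ge0$ by convexity. Now pass to the limit in the equation, and in the energy inequality integrated against non-negative functions of time.
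\end{proof}

\begin{proposition}[Weak--strong stability, cf.\ \cite{BDS,Se}]\label{prop:ws}
Let $\bar u$ be a smooth solution of \eqref{NS} with data $(\bar u_0,\bar f)$. There is $C=C(\bar u,\nu)$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item if $\nu=0$, every subsolution for $(u_0,f)$ satisfies, for a.e.\ $t$,
\[
y(t):=\|u-\bar u\|^2+\tr R(\T^3)+2\mu(\T^3\times(0,t))\le C\big(\|u_0-\bar u_0\|+\|f-\bar f\|_{L^1_tL^2_x}\big)^2;
\]
\item if $\nu>0$, every Leray--Hopf solution with data $(\bar u_0,f)$ satisfies
\[
\|u-\bar u\|_{L^\infty_tL^2_x\cap L^2_tH^1_x}\le C\|f-\bar f\|_{L^1_tL^2_x+L^2_tH^{-1}_x}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Testing \eqref{eq:sub} with $\bar u$ and using \eqref{eq:budget} gives
\[
y(t)\le\|u_0-\bar u_0\|^2-2\int_0^t\!\!\int\nabla\bar u:\big((u-\bar u)\otimes(u-\bar u)+R\big)+2\int_0^t(f-\bar f,u-\bar u).
\]
Gr\"onwall's lemma yields (i). For (ii) the same inequality holds with $R=0$ and $\mu$ replaced by $\nu|\nabla(u-\bar u)|^2$.
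\end{proof}

We shall also use the following four facts.
\begin{enumerate}[label=\textbf{F.\arabic*},ref=F.\arabic*]
\item\label{F1} There is a Fourier multiplier $\mathcal R$ of order $-1$, with symmetric matrix values, such that $\dv\mathcal Rw=w$ when $w$ has mean zero \cite{DLS13}. It is compact on $L^2$.
\item\label{F2} A smooth positive definite matrix field on $\T^3\times[0,T]$ is a finite sum $\sum a_k^2\,b_k\otimes b_k$, with $a_k$ smooth and $b_k\in\mathbb Z^3$ constant. This is Nash's decomposition, see \cite{DS}.
\item\label{F3} For each $\eps>0$ there is a smooth, mean-zero, divergence-free field $b$ on $\T^2$ whose inverse flow $Y(s,\xi)$ satisfies $|Y_1(1,\xi)-\xi_2|<\eps$ outside a set of measure $\eps$. Indeed the $BV$ field $\nabla^\perp\max(\xi_1^2,\xi_2^2)$ on $[-\frac12,\frac12]^2$ makes a quarter turn in unit time \cite{De}, and the flows of its mollifications converge in measure \cite{Am}.
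\item\label{F4} If $A$ is smooth and $A'>0$, the equation $\partial_\sigma U=(A(U_y))_y$ on $\T$ has a global smooth solution for each smooth datum, and $\max|U_y|$ does not increase \cite{LSU}.
\end{enumerate}

\section{Exchange of energy between shear flows}\label{sec:shear}

\subsection{Switching between waves}
Let $v$ be a smooth divergence-free field defined for $t\ge t_1$. In this subsection all phases are transported by $v$, and amplitudes refer to the phases at time $t_1$.

\begin{definition}[Switching]\label{def:switch}
Let $W,W'$ be amplitudes for single phases $\phi,\phi'$. We say that $(\phi,W)$ \emph{switches} to $(\phi',W')$ if, for all $\eps>0$ and $s_0\ge0$, there are $S>s_0$ and $C$ such that for all large $\lambda$ there is a path $u$ on $[t_1+s_0/\lambda,\,t_1+S/\lambda]$ with these properties:
\begin{enumerate}[label=(\roman*)]
\item $u-v$ is the curl of a field bounded by $C/\lambda$, and $|\nabla^ju|\le C\lambda^j$ for $j=0,1,2$;
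\item $u$ has cost at most $\eps$;
\item in $L^2$, the path starts within $\eps$ of $v+W(x,\lambda\phi)$ and ends within $\eps$ of $v+W'(x,\lambda\phi')$, where $v,\phi,\phi'$ are evaluated at the current time.
\end{enumerate}
\end{definition}

This relation is transitive. The value of $s_0$ plays no role in our constructions, so we write them for $s_0=0$.

Let $U(s,x,\xi)$, $0\le s\le S$, be a smooth family of amplitudes for $\Phi$, with potentials $\Psi$, and set
\[
u=v+\lambda^{-1}\curl\big(\Psi(s,x,\lambda\Phi(t,x))\big),\qquad s=\lambda(t-t_1).
\]
Then (i) holds and $u=v+U+O(\lambda^{-1})$. Since $\Phi$ is transported, for any smooth $P(s,x,\xi)$ we have
\[
\partial_tu+u\cdot\nabla u+\nabla\big(P(s,x,\lambda\Phi)\big)=\lambda\big(\partial_sU+U\cdot\tn U+\tn P\big)+O(1).
\]
The time interval has length $S/\lambda$, so
\begin{equation}\label{eq:fast}
\limsup_{\lambda\to\infty}\ \operatorname{cost}(u)\le\int_0^S\big\|\partial_sU+U\cdot\tn U+\tn P\big\|_{L^2(dx\,d\xi)}\,ds .
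\end{equation}

First we turn the layers of a wave while keeping the direction of its velocity.

\begin{lemma}[Rearrangement]\label{lem:turn}
Suppose that $\nabla\phi$ and $\nabla\phi'$ are everywhere independent, and that the amplitude $W$ is orthogonal to both. Then $(\phi,W)$ switches to $(\phi',W)$.
\end{lemma}
\begin{proof}
Take $\Phi=(\phi,\phi')$, and take $b,Y$ from \ref{F3}. Let $B(x,\xi)$ be the combination of $\nabla\phi$ and $\nabla\phi'$ with $B\cdot\nabla\phi=b_1(\xi)$ and $B\cdot\nabla\phi'=b_2(\xi)$. For $\eta>0$ put
\[
U=\eta B+W\big(x,Y_1(\eta s,\xi)\big),\qquad 0\le s\le1/\eta .
\]
This is an amplitude, and $U\cdot\tn=\eta\,b\cdot\nabla_\xi$. Hence $\partial_sU+U\cdot\tn U=\eta^2b\cdot\nabla_\xi B$, and the right side of \eqref{eq:fast} is $O(\eta)$ with $P=0$. Choose $b$ so that $W(x,Y_1(1,\xi))$ is close to $W(x,\xi_2)$ in $L^2$, and then choose $\eta$ small.
\end{proof}

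\subsection{Thin jets}
In this subsection and the next, points of $\T^3$ are written $(x,y,z)$. A \emph{profile} is a smooth mean-zero function of $y$. A pair of profiles $(U,V)$ stands for the stationary \emph{shear flow} $(U(y),0,V(y))$.

For shear flows $Z,Z'$, let $d(Z,Z')$ be the infimum of
\[
\|u(\text{start})-Z\|+\operatorname{cost}(u)+\|u(\text{end})-Z'\|
\]
over all mean-zero paths $u$, of any duration. Then $d$ satisfies the triangle inequality and $d(Z,Z')\le\|Z-Z'\|$. Time reversal gives $d(Z,Z')=d(-Z',-Z)$, and $d$ is unchanged when $x$ and $z$ are interchanged.

For a profile $X$ set
\[
m=1+X_y^2,\qquad L(X)=\int_0^1\sqrt m\,dy,\qquad F(X)=L(X)^{-3}\Big(\frac{X_y}{\sqrt m}\Big)_y .
\]
We place jets along the curves $x=X(t,y)+\text{const}$, whose length is $L$. They will have squared norm $\kappa/L^2$, and will exert the force $-\kappa F(X)$ on the shear.

Given $\kappa>0$ and small $\delta>0$, fix a smooth $\zeta:\T\to[0,1]$ with $\av{\zeta}=\delta$, equal to $1$ on some interval. Fix a smooth $J$ supported in that interval, with $\av{J}=0$ and $\av{J^2}=\kappa$.

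\begin{lemma}[Jets]\label{lem:jets}
Let $X(t)$, $|t|\le T_1$, be a smooth family of profiles with $X(0)=0$ and $X_t(0)=U$. Let $V$ be a profile and $\eps>0$. For all small $\delta$ there are smooth mean-zero paths $u_\lambda$ on $[-T_1,T_1]$ such that, in the sense of upper limits as $\lambda\to\infty$,
\begin{gather}
\operatorname{cost}(u_\lambda)\le\int_{-T_1}^{T_1}\|X_{tt}+\kappa F(X)\|\,dt+\eps,\label{eq:j1}\\
\|u_\lambda(t)-(X_t,0,V)\|\le\sqrt\kappa/L(X(t))+\eps\quad\text{for each }t,\label{eq:j2}\\
\big\|u_\lambda(s/\lambda)-\big(U,J(\lambda x-sU),V\big)\big\|\le\eps\quad\text{for each fixed }s.\label{eq:j3}
\end{gather}
\end{lemma}
\begin{proof}
Let $r(t,y)=L^{-1}\int_0^y\sqrt m$ be the normalised arc length. Both $r_y$ and $r_t$ are periodic in $y$. Let $\chi$ be periodic with $\chi'=(\zeta-\delta)/(1-\delta)$. Define functions of $(t,y,\alpha)$ by
\[
\Theta=\alpha+\chi(\alpha)(r_y-1),\qquad h=\partial_\alpha\Theta=1+\chi'(r_y-1),\qquad c=\frac{J(\alpha)L^{-2}-\chi'(\alpha)r_t}{h}.
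\]
For small $\delta$, the function $h$ is bounded above and below by positive constants independent of $\delta$. With averages taken in $\alpha$,
\begin{equation}\label{eq:cont}
h_t+(hc)_y=0,\qquad\av{h}=1,\qquad\av{hc}=0 .
\end{equation}
Define the label $\alpha(t,x,y)$ by $x=X+\Theta/\lambda$. Let $\Dt=\partial_t+c\,\partial_y$, acting at fixed $\alpha$, and set
\[
u=\big(\Dt(X+\Theta/\lambda),\ c,\ (1-\zeta(\alpha))V\big).
\]
This is a smooth periodic field, independent of $z$. The label is constant along its trajectories, so $\Dt$ is its material derivative. Since $dx\,dy=\lambda^{-1}h\,d\alpha\,dy$, the first identity in \eqref{eq:cont} says that $\dv u=0$.

Below, terms $O(\lambda^{-1})$ may depend on $\delta$. The mean of $u$ is $(O(\lambda^{-1}),0,O(\delta))$. Let $u_\lambda$ be $u$ seen from the frame that moves with this mean and coincides with the original frame at $t=0$. This translates $u$ in $x$ and $z$, and removes the means of $u$ and of its acceleration. It is therefore enough to estimate the acceleration of $u$ modulo gradients and constants.

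The third component of the acceleration is $(1-\zeta)cV_y=O(|\chi'|)$, and $\av{|\chi'|^2}=O(\delta)$. The first two components are $(\Dt^2X,\Dt c)+O(\lambda^{-1})$. By \eqref{eq:cont},
\[
M:=\av{h\,\Dt^2X}=X_{tt}+\big(\av{hc^2}X_y\big)_y .
\]
On the support of $J$ we have $\chi'=1$ and $h=r_y=\sqrt m/L$. Therefore
\[
\av{hc^2}=\frac{\kappa}{L^3\sqrt m}+r_t^2\av{|\chi'|^2/h},\qquad M=X_{tt}+\kappa F(X)+O(\delta).
\]
Choose $P(t,y,\alpha)$, periodic in $\alpha$, with $\partial_\alpha P=h(\Dt^2X-M)$. Since $\lambda^{-1}\nabla\alpha=h^{-1}(1,-X_y)+O(\lambda^{-1})$,
\[
(\Dt^2X,\Dt c)-\nabla(P/\lambda)=\big(M,\ \Dt c+X_y\Dt^2X-X_yM\big)+O(\lambda^{-1}).
\]
Expanding $\Dt^2X=X_{tt}+2cX_{ty}+c^2X_{yy}+X_y\Dt c$ gives
\[
\Dt c+X_y\Dt^2X=\Gamma+X_yX_{tt},\qquad\Gamma:=(mc)_t+\tfrac12(mc^2)_y .
\]
The field $(0,X_y(X_{tt}-M),0)$ depends only on $(t,y)$, so it is a gradient plus a constant.

It remains to bound $\Gamma$. Where $J=0$ we have $\Gamma=O(|\chi'|)$. On the support of $J$,
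\[
mc=r_y(J-L^2r_t),\qquad\tfrac12mc^2=\tfrac12J^2L^{-2}-Jr_t+\tfrac12L^2r_t^2 .
\]
Thus the terms of $\Gamma$ containing $J$ cancel, and $\Gamma=O(1)$ there. So $\|\Gamma\|=O(\delta^{1/2})$, which proves \eqref{eq:j1}.

The first two components of $u-(X_t,0,V)$ are $c\,(X_y,1)+O(\lambda^{-1})$, and $\int m\av{hc^2}\,dy=\kappa/L^2+O(\delta)$. This gives \eqref{eq:j2}. At $t=s/\lambda$, the quantities $X_y$, $L-1$, $r_y-1$ and $r_t$ are all $O(\lambda^{-1})$, and $\alpha=\lambda x-sU+O(\lambda^{-1})$. The change of frame shifts $x$ by only $O(\lambda^{-2})$. This gives \eqref{eq:j3}.
\end{proof}

For a non-zero profile $U$ write $\TV(U)=\int|U_y|\,dy\ge\|U\|$, and define
\[
A_U(p)=\int_0^\infty L(tU)^{-3}\frac{tp}{\sqrt{1+t^2p^2}}\,dt,\qquad G[U]=-\big(A_U(U_y)\big)_y=-\int_0^\infty F(tU)\,dt .
\]
Jensen's inequality gives $L(tU)\ge(1+t^2\TV(U)^2)^{1/2}$. Hence the integrals converge, $G$ is continuous from the non-zero profiles with the $C^2$ norm into $L^2$, and
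\begin{equation}\label{eq:G}
|A_U|\le\frac1{\TV(U)},\qquad(G[U],U)=\int_0^\infty L(tU)^{-3}\frac{d}{dt}L(tU)\,dt=\frac12 .
\end{equation}

\begin{lemma}[Exchange]\label{lem:exch}
Uniformly for $U,V$ in a $C^\infty$-compact set of non-zero profiles,
\[
d\big((U+\kappa G[U],V),\ (U,V+\kappa G[V])\big)=o(\kappa)\qquad\text{as }\kappa\downarrow0.
\]
Here $d$ is extended to $L^2$ profiles by the same definition.
\end{lemma}
\begin{proof}
Fix $T_0\ge1$ and an even cut-off $0\le\omega\le1$, equal to $1$ on $[-T_0,T_0]$ and supported in $[-2T_0,2T_0]$. Define $X$ by
\[
X_{tt}=-\kappa\,\omega(t)F(tU),\qquad X(0)=0,\quad X_t(0)=U .
\]
Then $\|X-tU\|_{C^2}\le C(T_0)\kappa|t|$. For small $\kappa$ and $|t|\ge T_0$, both $F(X)$ and $F(tU)$ are bounded by $C/t^2$, with $C$ independent of $T_0$. Hence
\[
\int_\R\|X_{tt}+\kappa F(X)\|\,dt\le C(T_0)\kappa^2+C\kappa/T_0 .
\]
Moreover $\|X_t-U-\kappa G[U]\|\le C\kappa/T_0$ for $|t|\ge2T_0$. Choose $T_1\ge2T_0$ so large that $\sqrt\kappa/L(X(\pm T_1))\le\kappa^2$, and apply Lemma \ref{lem:jets} with $\eps=\kappa^2$. Do the same with $(x,U)$ and $(z,V)$ interchanged, using the same $T_1$, $\delta$ and $J$.

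Follow the first path on $[-T_1,0]$. Next apply Lemma \ref{lem:turn} with
\[
v=(U,0,V),\qquad\phi=x-tU,\qquad\phi'=z-tV,\qquad W=(0,J(\theta),0)
\]
and tolerance $\kappa^2$. This gives a path on some interval $[0,S/\lambda]$. Finally follow the second path on $[S/\lambda,T_1]$. For large $\lambda$ the two jumps are $O(\kappa^2)$, by \eqref{eq:j3}. By \eqref{eq:j1} and \eqref{eq:j2}, the quantity to be estimated is at most $C(T_0)\kappa^2+C\kappa/T_0$. Since $T_0$ is arbitrary, it is $o(\kappa)$.
\end{proof}

\subsection{Joining shear flows}
Repeated exchanges move one component along the parabolic equation $\partial_\sigma U=-G[U]$, and the other along the backward equation. Approximate solutions will be enough.

\begin{lemma}[Relaxation]\label{lem:relax}
Let $U_0$ be a profile, $0<\sigma_*<\|U_0\|^2$ and $\eps>0$. There is a continuous, piecewise smooth family of non-zero profiles $U(\sigma)$, $0\le\sigma\le\sigma_*$, starting at $U_0$, with
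\[
\int_0^{\sigma_*}\|\partial_\sigma U+G[U]\|\,d\sigma\le\eps,\qquad\big|\|U(\sigma)\|^2-\|U_0\|^2+\sigma\big|\le\eps .
\]
\end{lemma}
\begin{proof}
Let $A^N_U$ be defined like $A_U$, with the integral taken over $[0,N]$, where $N\ge1$. On consecutive intervals $I_i=[\sigma_i,\sigma_i+\tau]$, use \ref{F4} to solve
\[
\partial_\sigma U=\big(A^N_{U(\sigma_i)}(U_y)\big)_y .
\]
Then $|U_y|\le\max|\partial_yU_0|$. On this range $(A^N_{U(\sigma_i)})'$ has a positive lower bound independent of $N$ and $\tau$. Multiplying by $U_{yy}$ gives $\int\|U_{yy}\|^2d\sigma\le C$, with $C$ independent of $N$ and $\tau$. Also
\[
\partial_\sigma U+G[U]=\big(A^N_{U(\sigma_i)}-A_{U(\sigma)}\big)'(U_y)\,U_{yy}.
\]

Work for as long as $\|U\|^2\ge\frac12(\|U_0\|^2-\sigma_*)$. Then $L(tU)\ge ct$, so $|(A^N_U-A_U)'|\le C/N$. An integration by parts gives $|\partial_\sigma L(tU)|\le C_N\|U_{yy}\|^2$ for $t\le N$. Hence
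\[
\big|(A^N_{U(\sigma_i)}-A^N_{U(\sigma)})'\big|\le C_N\int_{I_i}\|U_{yy}\|^2\qquad\text{for }\sigma\in I_i .
\]
Since $\int_{I_i}\|U_{yy}\|\le C\sqrt\tau$, the total residual is at most $C/N+C_N\sqrt\tau$. We make this as small as we wish by choosing $N$ and then $\tau$. By \eqref{eq:G}, $\frac{d}{d\sigma}\|U\|^2=-1+2(\partial_\sigma U+G[U],U)$. This gives the second estimate, and shows that the lower bound on $\|U\|$ persists up to $\sigma_*$.
\end{proof}

\begin{proposition}[Energy is the only obstruction]\label{prop:shear}
If $Z,Z'$ are shear flows with $\|Z\|=\|Z'\|$, then $d(Z,Z')=0$.
\end{proposition}
\begin{proof}
Let $U(\sigma)$ and $V(\sigma)$ be two families from Lemma \ref{lem:relax}, with the same $\sigma_*$ and $\eps$. Divide $[0,\sigma_*]$ into steps of length $\kappa$, and apply Lemma \ref{lem:exch} to $U(\sigma+\kappa)$ and $V(\sigma_*-\sigma)$ on each step $[\sigma,\sigma+\kappa]$. Sum by the triangle inequality and let $\kappa\to0$. This gives
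\begin{equation}\label{eq:chain}
d\big((U(0),V(\sigma_*)),\ (U(\sigma_*),V(0))\big)\le2\eps .
\end{equation}
Let $U(0)=U_0\ne0$ and $\sigma_*=\|U_0\|^2-\eta^2$, with $\eta>0$ small. Then $\|U(\sigma_*)\|\to\eta$ as $\eps\to0$.

If $V(0)=V_1$ has the same norm as $U_0$, then also $\|V(\sigma_*)\|\to\eta$. Hence
\begin{equation}\label{eq:one}
d\big((U_0,0),(0,V_1)\big)=0\qquad\text{whenever }\|U_0\|=\|V_1\| .
\end{equation}

Now let $V_0$ be any profile, and take $V(0)=V_0(y)+U_0(ky)$ with $k\in\mathbb N$. Keep $\eta$ fixed, and let $k\to\infty$ and $\eps\to0$. We claim that $\|V(\sigma_*)-V_0\|\to\eta$. Uniformly in $\sigma$,
\begin{equation}\label{eq:Vnorm}
\|V(\sigma)\|^2=\|V_0\|^2+\|U_0\|^2-\sigma+o(1).
\end{equation}
So $\|V(\sigma)-V_0\|$ and $\TV(V(\sigma))$ are bounded below by a constant $c>0$. Integrating the equation for $V$ in $y$, and using \eqref{eq:G}, we find a periodic antiderivative $Q(\sigma)$ of $V(\sigma)-V_0$ with
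\[
\|Q(\sigma)\|_\infty\le\frac Ck+\eps+\int_0^\sigma\frac{d\sigma'}{\TV(V(\sigma'))}.
\]
On the other hand, integration by parts gives
\[
c^2\le\|V-V_0\|^2\le\|Q\|_\infty\big(\TV(V)+\TV(V_0)\big)\le C\|Q\|_\infty\TV(V).
\]
Thus $1/\TV(V)\le C\|Q\|_\infty$, and $\|Q(\sigma_*)\|_\infty\to0$ by Gr\"onwall's lemma. So $V(\sigma_*)\to V_0$ weakly, and \eqref{eq:Vnorm} proves the claim.

By \eqref{eq:chain}, for every shear flow $Z=(U_0,V_0)$ we can therefore find $V_1$ with both $d(Z,(0,V_1))$ and $|\|V_1\|-\|Z\||$ arbitrarily small. This is trivial if $U_0=0$. By \eqref{eq:one} with the components interchanged, $d(Z,(U_*,0))=0$ for every profile with $\|U_*\|=\|Z\|$. In the same way $d((U_*,0),Z')=d(-Z',(-U_*,0))=0$.
\end{proof}

We return to the setting of Definition \ref{def:switch}, and carry out these transitions at high frequency and at all points at once.

\begin{proposition}[Switching]\label{prop:switch}
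Suppose that $\nabla\phi$ and $\nabla\phi'$ are everywhere independent, and that $\av{|W|^2}=\av{|W'|^2}>0$ at every point of $\T^3$. Then $(\phi,W)$ switches to $(\phi',W')$.
\end{proposition}
\begin{proof}
Let $W_*=(2\av{|W|^2})^{1/2}\sin(2\pi\theta)\,n$, where $n$ is the unit vector along $\nabla\phi\times\nabla\phi'$. By Lemma \ref{lem:turn}, $(\phi,W_*)$ switches to $(\phi',W_*)$. So it suffices to switch between two amplitudes $W,W'$ for the \emph{same} phase $\phi$, with $\av{|W|^2}=\av{|W'|^2}$.

Call a matrix $K$ a frame at $x$ if its second row is $\nabla\phi(x)$ and $K/|\nabla\phi(x)|$ is orthogonal. Then $KW(x,\xi_2)$ and $KW'(x,\xi_2)$ are shear flows on $\T^3_\xi$ of equal norm. As $x$ and $K$ vary, these pairs form a compact set in $L^2\times L^2$. Choose an $\eps$-net of $N$ pairs in this set. By Proposition \ref{prop:shear} and Remark \ref{rem:jump}, the two members of the $i$th pair are joined by a smooth mean-zero flow with
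\[
\partial_sU_i+U_i\cdot\nabla_\xi U_i+\nabla_\xi P_i=F_i,\qquad\dv_\xi U_i=0,\qquad\int_0^S\|F_i\|\,ds\le\eps/N .
\]
Shear flows are stationary, so $S$ can be taken independent of $i$.

Divide $\T^3$ into cubes of side $\rho$. For a cube with centre $x_0$, choose a frame $K$ at $x_0$ and a nearest pair $i$ in the net. Near the cube take $\Phi=(\phi_1,\phi,\phi_3)$, where $\phi_1,\phi_3$ are affine at time $t_1$ and $\nabla\Phi(x_0)=K$. With a cut-off $0\le\chi\le1$ supported inside the cube, put
\[
U=\chi\,(\nabla\Phi)^{-1}U_i(s,\xi),\qquad P=\chi\,|\nabla\phi(x_0)|^{-2}P_i(s,\xi).
\]
Then $U$ is an amplitude, $U\cdot\tn=\chi\,U_i\cdot\nabla_\xi$, and $K^{-1}=|\nabla\phi(x_0)|^{-2}K^{\mathsf T}$. Therefore
\[
\partial_sU+U\cdot\tn U+\tn P=\chi\,(\nabla\Phi)^{-1}F_i+O(\chi-\chi^2)+O(\rho),
\]
where the constants depend on the $N$ flows but not on $\rho$ or $\chi$.

Add the resulting waves, whose supports are disjoint. Grouping the cubes according to $i$, the terms with $F_i$ contribute at most $C\sum_i\int\|F_i\|\,ds\le C\eps$ to \eqref{eq:fast}, where $C$ depends only on $\phi$. The other terms contribute at most $\eps$, once $\rho$ is small and $\chi=1$ outside a set of small measure. The errors at the two end points are then also at most $C\eps$.
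\end{proof}

\section{Vanishing viscosity}\label{sec:vv}

We first treat smooth subsolutions in which the energy of the oscillations obeys a local balance.

\begin{definition}[Balanced flow]
A \emph{balanced flow} with smooth divergence-free force $g$ consists of smooth $(v,R,q,D)$ on $\T^3\times[0,T]$, with $\dv v=0$ and $R$ symmetric, such that, for $e=\frac12\tr R$,
\begin{gather}
\partial_tv+\PP\dv(v\otimes v+R)=g,\label{eq:b1}\\
\partial_te+\dv(ev+q)+R:\nabla v+D=0.\label{eq:b2}
\end{gather}
We require that $e>0$, that the entries of $R-\frac23eI$ are at most $e/10$ in absolute value, and that either $D>0$ everywhere or $D\equiv0$.
\end{definition}

\begin{proposition}[Realisation]\label{prop:real}
For every balanced flow there are smooth solutions $u_n$ of \eqref{NS}, with $\nu_n\to0$ and $f_n\to g$ in $L^1_tL^2_x$, which converge to $(v,D)$ and satisfy
\[
\tfrac12\|u_n(0)\|^2\to\int\big(\tfrac12|v|^2+e\big)(0),\qquad\limsup_{n\to\infty}\iint|u_n-v|^3\le C_0\iint\big(e^{3/2}+|q|\big).
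\]
The constant $C_0$ is absolute. We have $\nu_n>0$ if $D>0$, and $\nu_n=0$ if $D\equiv0$.
\end{proposition}
\begin{proof}
We choose $\delta$ small, then $\tau$ small, then $\lambda$ large. Constants in $O(\delta)$ depend only on the balanced flow. Those in $O(\tau)$ may depend on $\delta$, and those in $O(\lambda^{-1})$ on both $\delta$ and $\tau$.

\emph{Step 1: amplitudes.} Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis. For $\{j,k,l\}=\{1,2,3\}$, define a symmetric matrix $R^j$ and a vector $q^j$ by
\[
R^j\mathbf e_j=0,\qquad R^j_{kk}=e+R_{kk}-R_{ll},\qquad R^j_{kl}=3R_{kl},\qquad q^j=\tfrac32(q-q_j\mathbf e_j).
\]
Then $R^j$ is positive definite on $\mathbf e_j^\perp$ and has trace $2e$. The averages of $R^j$ and $q^j$ over $j$ are $R$ and $q$.

We claim that there are $\eta\ge0$ and smooth $W^j(t,x,\theta)\perp\mathbf e_j$, with $\av{W^j}=0$, such that
\begin{equation}\label{eq:mom}
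\av{W^j\otimes W^j}=R^j+O(\delta),\quad\tfrac12\av{|W^j|^2W^j}=q^j+O(\delta),\quad\eta\av{|\partial_\theta W^j|^2}=D+O(\delta)
\end{equation}
in $C^1$, and $\av{|W^j|^3}\le C_0(e^{3/2}+|q|+\delta)$. To see this put $Q_k^\pm=((q^j_k)^2+\delta^2)^{1/2}\pm q^j_k$, and take
\[
W^j=\sum_{k\ne j}g_k(\theta)\,(R^j)^{1/2}\mathbf e_k+\sum_{k\ne j}\sum_\pm\pm\,h_k^\pm(\theta)\,(Q_k^\pm)^{1/3}\mathbf e_k+\ell(\theta)\,D^{1/2}\mathbf e_l ,
\]
where $l\neq j$ and the seven functions of $\theta$ have mean zero and disjoint supports. They are chosen in this order.
\begin{itemize}
\item The $g_k$ are fixed, with $\av{g_k^2}=1$ and $\av{g_k^3}=0$.
\item Each $h=h_k^\pm$ has $\av{h^3}=1$ and $\av{|h|^3}\le2$, and is so concentrated that $\av{h^2}$ is negligible.
\item Next $\eta>0$ is so small that these six terms contribute $O(\delta)$ to the third average in \eqref{eq:mom}.
\item Finally $\ell$ has $\eta\av{|\ell'|^2}=1$, and oscillates so fast that $\max|\ell|$ is negligible.
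\end{itemize}
If $D\equiv0$ we take $\eta=0$ and $\ell=0$. In both cases we set $\nu=\eta/\lambda^2$.

\emph{Step 2: time slots.} Divide $[0,T]$ into slots of length $\tau$, and give them the types $j=1,2,3$ cyclically. Let $\gamma_j(t)=\int_0^t(1_{\text{type }j}-\frac13)=O(\tau)$, and put
\[
\bar v=v-\sum_j\gamma_j\,\PP\dv R^j,\qquad\bar e=e-\sum_j\gamma_j\,(\dv q^j+R^j:\nabla v).
\]
These are continuous in time, and on each slot their derivatives are bounded independently of $\tau$. On a slot of type $j$, equations \eqref{eq:b1} and \eqref{eq:b2} give
\begin{equation}\label{eq:slot}
\begin{gathered}
\partial_t\bar v+\PP\dv(\bar v\otimes\bar v+R^j)=g+O(\tau),\\
\partial_t\bar e+\dv(\bar e\bar v+q^j)+R^j:\nabla\bar v+D=O(\tau).
\end{gathered}
\end{equation}

\emph{Step 3: the flow within a slot.} Consider a slot $[t_0,t_1]$ of type $j$. Let $\phi$ be transported by $\bar v$, with $\phi(t_0)=x_j$. For an amplitude $W(t,x,\theta)$ put $u=\bar v+[W]_\lambda$. In the notation of Definition \ref{def:wave}, let $\beta=\nabla\phi\cdot\curl_x\Psi$, so that $\partial_\theta\beta=-\dv_xW$. Since $\phi$ is transported and $W\cdot\nabla\phi=0$, there are no terms of order $\lambda$ in
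\[
\partial_tu+u\cdot\nabla u-\nu\Delta u=\partial_t\bar v+\bar v\cdot\nabla\bar v+(\partial_tW+\mathcal N)(t,x,\lambda\phi)+O(\lambda^{-1}),
\]
where
\[
\mathcal N=\bar v\cdot\nabla_xW+W\cdot\nabla\bar v+W\cdot\nabla_xW+\beta\,\partial_\theta W-\eta|\nabla\phi|^2\partial_\theta^2W .
\]
Integration by parts in $\theta$ gives
\begin{align}
\av{\mathcal N}&=\dv\av{W\otimes W},\label{eq:N1}\\
\av{W\cdot\mathcal N}&=\dv\av{\tfrac12|W|^2(\bar v+W)}+\av{W\otimes W}:\nabla\bar v+\eta|\nabla\phi|^2\av{|\partial_\theta W|^2}.\label{eq:N2}
\end{align}

Let $\Pi(t,x)$ be the orthogonal projection onto $\nabla\phi^\perp$. Let $W_0$ be $W^j(t_0)$ multiplied by the positive function of $x$ which makes $\frac12\av{|W_0|^2}=\bar e(t_0)$. This factor is $1+O(\delta)+O(\tau)$ in $C^1$. Let $\mathcal N_0$ be $\mathcal N$ computed from $W_0$ at time $t_0$, and set
\[
W(t)=\Pi(t)\Big(W_0-(t-t_0)\,\Pi(t_0)\big(\mathcal N_0-\av{\mathcal N_0}\big)\Big).
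\]
Since $\Pi(\partial_t\Pi)\Pi=0$, the quantity $\Pi(\partial_tW+\mathcal N-\av{\mathcal N})$ vanishes at $t_0$. It is therefore $O(\tau)$ on the slot. The complementary part of $\partial_tW+\mathcal N-\av{\mathcal N}$ has the form $\partial_\theta P\,\nabla\phi$ with $P$ periodic, so it is a gradient up to $O(\lambda^{-1})$. By \eqref{eq:mom}, \eqref{eq:slot} and \eqref{eq:N1}, the $(\nu,g)$-cost of $u$ on the slot is
\begin{equation}\label{eq:slotcost}
\tau\big(O(\delta)+O(\tau)\big)+O(\lambda^{-1}).
\end{equation}
At $t_0$ we also have $\partial_t\frac12\av{|W|^2}=-\av{W\cdot\mathcal N}$. Comparing \eqref{eq:N2} with \eqref{eq:slot} gives
\begin{equation}\label{eq:slotenergy}
\tfrac12\av{|W(t_1)|^2}=\bar e(t_1)+\tau\big(O(\delta)+O(\tau)\big).
\end{equation}

\emph{Step 4: joining the slots.} At time $t_1$, rescale $W(t_1)$ so that its energy is exactly $\bar e(t_1)$. Since $\bar e$ is bounded below, \eqref{eq:slotenergy} shows that this jump is also of the size \eqref{eq:slotcost}, up to a term which vanishes as $\lambda\to\infty$. The amplitude now has the same energy, at every point, as the initial amplitude of the next slot. The gradients of the two phases are $\mathbf e_j+O(\tau)$ and the next basis vector, so they are independent.

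Continue $\phi$ past $t_1$ by transport, and apply Proposition \ref{prop:switch} with tolerance $\tau^2$. We use the resulting path on the first $S/\lambda$ of the next slot, and then jump to the flow of Step 3 on that slot. For large $\lambda$ this costs $O(\tau^2)$. During the switch, $u$, $g$, $\nu\Delta u$ and $\nu|\nabla u|^2$ are bounded independently of $\lambda$. Their contributions to the cost, the dissipation and the $L^3$ norm therefore vanish as $\lambda\to\infty$.

We have obtained a path on $[0,T]$ whose $(\nu,g)$-cost is $O(\delta)+O(\tau)+o(1)$. It satisfies $u-\bar v\to0$ in $H^{-1}$, uniformly in time. By \eqref{eq:mom}, the weak limit of $\nu|\nabla u|^2$ is $D+O(\delta)+O(\tau)$. The initial energy and the $L^3$ norm have the required limits by Step 1. Apply Remark \ref{rem:jump}, and let $\lambda\to\infty$, $\tau\to0$ and $\delta\to0$ in that order. The energy identity bounds the solutions in $L^\infty_tL^2_x$, so they converge in $C_w$.
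\end{proof}

It remains to approximate a general subsolution by balanced flows.

\begin{proposition}\label{prop:suff}
Let $(u,\mu)$ be a subsolution with excess $\gamma$ for $(u_0,f)$. There are smooth solutions of \eqref{NS} converging to $(u,\mu)$, with positive $\nu_n\to0$, with $f_n\to f$ in $L^1_tL^2_x$, and with $\limsup\|u_n(0)-u_0\|^2\le2\gamma$. If $\mu=0$, one may instead take $\nu_n=0$.
\end{proposition}
\begin{proof}
We find balanced flows with $v\to u$ in $C_w$, $D\to\mu$ and $g\to f$, whose initial energies $\int(\frac12|v|^2+e)(0)$ tend to $\frac12\|u_0\|^2+\gamma$. Proposition \ref{prop:real} and a diagonal argument then give the result. The bound on $u_n(0)-u_0$ follows from weak convergence and the limit of the norms.

\emph{Step 1: smoothing.} Let a bar denote convolution with a smooth probability density which averages over $B_\ell(x)\times(t,t+\ell)$. On $[0,T-\ell]$ put
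\begin{equation}\label{eq:moll}
v=\bar u,\qquad R^0=\overline{u\otimes u+R}-v\otimes v\ge0,\qquad g=\bar f,\qquad D=\bar\mu .
\end{equation}
These satisfy \eqref{eq:b1}. Transfer them to $[0,T]$ by the scaling
\begin{equation}\label{eq:scale}
(v,R^0,g,D)(t)\mapsto(\vartheta v,\vartheta^2R^0,\vartheta^2g,\vartheta^3D)(\vartheta t),\qquad\vartheta=1-\ell/T .
\end{equation}
As $\ell\to0$, the fields $v$, $g$ and $D$ converge as required, and $\int_0^t(g,v)\to\int_0^t(f,u)$ uniformly. Fix $\eps>0$. Averaging \eqref{eq:budget} shows that, for small $\ell$ and all $t\in[0,T]$,
\begin{equation}\label{eq:strict}
\tfrac12\int\big(|v|^2+\tr R^0\big)<B_v(t):=\tfrac12\|u_0\|^2+\gamma+\eps+\int_0^t\Big((g,v)-\int D\,dx\Big).
\end{equation}
This remains true after adding a small multiple of $I$ to $R^0$ and a small positive constant to $D$. We omit the latter when $\mu=0$ and we want $\nu_n=0$.

\emph{Step 2: reducing the stress.} Write $R^0=\sum a_k^2\,b_k\otimes b_k$ by \ref{F2}. Choose pairwise non-parallel integer vectors $n_k\perp b_k$. Choose a smooth periodic $\psi$ with $\av{\psi}=0$, $\av{\psi^2}=1$ and $\av{|\psi|}\le\eta$. Put $\psi_k=\psi(\lambda n_k\cdot x)$ and
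\[
w=\sum_k[a_k\psi\,b_k]_\lambda=\sum_ka_k\psi_kb_k+O(\lambda^{-1}),
\]
where the $k$th wave has phase $n_k\cdot x$. Then $v'=v+w$ satisfies \eqref{eq:b1} with the stress
\begin{multline*}
R'=-v\otimes w-w\otimes v-\Big(w\otimes w-\sum_ka_k^2\psi_k^2\,b_k\otimes b_k\Big)\\
-\mathcal R\Big(\partial_tw+\sum_k(b_k\cdot\nabla a_k^2)(\psi_k^2-1)\,b_k\Big).
\end{multline*}
The argument of $\mathcal R$ has mean zero. It tends weakly to zero in $L^2$ as $\lambda\to\infty$, uniformly in $t$. Moreover $\int|\psi_k|\le\eta$, and $\int|\psi_k\psi_l|\le\eta^2$ for $k\ne l$. By \ref{F1}, for large $\lambda$ and all $t$,
\[
\|R'\|_{L^1}\le C\eta,\qquad\Big|\|v'\|^2-\int\big(|v|^2+\tr R^0\big)\Big|\le C\eta .
\]
Also $v'\to v$ in $C_w$, so $B_{v'}\to B_v$ uniformly.

\emph{Step 3: balancing.} Put
\[
R''=R'+\big(100(|R'|^2+\eta^2)^{1/2}+c(t)\big)I,\qquad e=\tfrac12\tr R'' ,
\]
where $c(t)$ is determined by $\int(\frac12|v'|^2+e)=B_{v'}$. By \eqref{eq:strict}, $c>0$ when $\eta$ is small and $\lambda$ is large. So $R''$ satisfies the pointwise conditions for a balanced flow, and \eqref{eq:b1} still holds. Since $\frac{d}{dt}\frac12\|v'\|^2=(g,v')+\int R'':\nabla v'$, the function
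\[
\partial_te+\dv(ev')+R'':\nabla v'+D
\]
has mean zero in space. It therefore equals $-\dv q$ for a smooth $q$, and $(v',R'',q,D)$ is a balanced flow. Finally let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Proposition \ref{prop:nec} with the case $\gamma=0$ of Proposition \ref{prop:suff}.
\end{proof}

\section{Uniqueness and non-uniqueness}\label{sec:nonu}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Leray--Hopf solutions exist for all data. By Proposition \ref{prop:nec}, all data therefore admit a subsolution $(u,\mu)$, and then $(u,0)$ is also one. Proposition \ref{prop:suff} with $\nu_n=0$ proves the density statement.

For each smooth Euler solution $\bar u$, take an open ball around its data, of radius at most $1/n$, on which the right side of Proposition \ref{prop:ws}(i) is less than $1/n$. The union $\mathcal O_n$ of these balls is open and dense. For data in $\bigcap_n\mathcal O_n$ we obtain smooth solutions $\bar u_n$ such that every subsolution has $R=0$, $\mu=0$ and $\sup_t\|u-\bar u_n\|^2\le1/n$. Thus $u$ is unique, lies in $C_tL^2_x$, and inherits the energy equality.

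Leray--Hopf solutions $u_n$ with $\nu_n\to0$ and \eqref{eq:data} converge to $u$ in $C_w$, by Proposition \ref{prop:nec}. Their energy inequality gives $\|u_n(t)\|^2\le\|u(t)\|^2+o(1)$ uniformly in $t$. Since $u([0,T])$ is compact in $H$, they converge in $C_tL^2_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Write $|\cdot|_1$ for the norm of $L^1_tL^2_x$, and $|\cdot|_*$ for the weaker norm of $L^1_tL^2_x+L^2_tH^{-1}_x$. We use three operations on subsolutions $z_1,\dots,z_N$ with excess $\gamma\le1$ and common data $(a,g)$. All data stay in a bounded set, so the constants $C$ are uniform.

\emph{(i) Changing the data.} Suppose $\|a'-a\|+|g'-g|_1\le\eta\le1$. Replace $u$ by $u'=u+a'-a+\int_0^t(g'-g)$. Replace $R$ by $R+S+|S|I$, where $S=u\otimes u-u'\otimes u'$. This gives subsolutions for $(a',g')$ with excess $\gamma+C\eta$, within $C\eta$ of the old ones.

\emph{(ii) Removing the excess.} Suppose $a$ is smooth, and let $\eta>0$. We claim that there is a force $g'$ with
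\[
|g'-g|_1\le C\sqrt\gamma+\eta,\qquad|g'-g|_*\le\eta,
\]
and that there are subsolutions for $(a,g')$ with excess $\eta$, within $\eta$ of the old ones.

Delay $g$ and the subsolutions by a short time $\tau$. Let $w=\psi(\lambda x_2)\mathbf e_1$, where $\av{\psi}=0$ and $\av{\psi^2}=\gamma/2$. Let $\varsigma(t)=\sin(\pi t/\tau)$. On $[0,\tau]$ take $\mu=0$ and
\begin{gather*}
u=a+\varsigma w,\qquad g'=\PP(a\cdot\nabla a)+\tfrac\pi\tau w,\qquad R=S+|S|I,\\
S=-\varsigma(a\otimes w+w\otimes a)+\big(\tfrac\pi\tau-\varsigma'\big)\mathcal Rw .
\end{gather*}
Then \eqref{eq:sub} holds. Having fixed $\tau$, concentrate $\psi$ and take $\lambda$ large. This makes $w$ as small as we like in $L^1$ and in $H^{-1}$, and hence makes $S$ small in $L^1$. Up to arbitrarily small errors, the work done by time $t\le\tau$ is $(1-\cos(\pi t/\tau))\|w\|^2$. This is at least the gain $\frac12\varsigma^2\|w\|^2$ in kinetic energy, and it equals $\gamma$ at $t=\tau$. The claim follows.

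\emph{(iii) Realising one subsolution.} Suppose $a$ is smooth and $\gamma>0$. Proposition \ref{prop:suff} gives smooth solutions converging to a chosen $z_i$. Join their initial values to $a$ over a very short time. We obtain smooth solutions with datum exactly $a$, with arbitrarily small viscosity, and with forces satisfying $|g'-g|_1\le2\sqrt\gamma$, which still converge to $z_i$.

Use (i) to pass to a smooth datum $a$ very close to $u_0$, with force $g_1=f$ and a small excess $\gamma_1>0$. At stage $m$, apply (iii) to $z_i$, where $i\equiv m\pmod N$. This gives a smooth solution $\bar u_m$ with viscosity $\nu_m<1/m$ and force $\bar g_m$. We take it within $1/m$ of $z_i$, measuring velocities in $L^2_tH^{-1}_x$ and dissipations by $d_*$. Use (i) to pass to the force $\bar g_m$, with excess $C\sqrt{\gamma_m}$. Then use (ii) with $\eta=\gamma_{m+1}\le\gamma_m/2$, and call the new force $g_{m+1}$. We have
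\[
|\bar g_m-g_m|_1\le2\gamma_m^{1/2},\qquad|g_{m+1}-\bar g_m|_1\le C\gamma_m^{1/4},\qquad|g_{m+1}-\bar g_m|_*\le\gamma_{m+1},
\]
and each $z_i$ has moved by at most $C\gamma_m^{1/2}$.

Hence $g_m\to g$ in $L^1_tL^2_x$, and the subsolutions converge to pairs $\tilde z_i$. All total changes are less than $\eps$ if $\gamma_1$ is small. Moreover $|g-\bar g_m|_*\le C\gamma_{m+1}^{1/2}$, and $\gamma_{m+1}$ is chosen after $\bar u_m$. By Proposition \ref{prop:ws}(ii), we can choose it so that every Leray--Hopf solution with viscosity $\nu_m$ and data $(a,g)$ is within $1/m$ of $\bar u_m$ in $L^\infty_tL^2_x\cap L^2_tH^1_x$. Along $m\equiv i\pmod N$ these solutions converge to $\tilde z_i$ as distributions, and in $C_w$ by Proposition \ref{prop:nec}.
\end{proof}

\section{Dissipation and inadmissibility}\label{sec:inad}

\begin{proof}[Proof of Theorem \ref{thm:wild}]
Every vanishing viscosity sequence for $(u_0,0)$ satisfies
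\begin{equation}\label{eq:en}
\tfrac12\|u_n(t)\|^2+\nu_n\int_0^t\|\nabla u_n\|^2=\tfrac12\|u_0\|^2+o(1)
\end{equation}
uniformly in $t$. This proves necessity in (a) and (b).

(a) If $\|u(t)\|\le\|u_0\|$, then $(u,0)$ is a subsolution with $R=0$. Apply Theorem \ref{thm:main}.

(b) Weak continuity and $\|u(t)\|\le\|u_0\|$ give $\|u(t)\|\to\|u_0\|$ as $t\to0$. So for any $\mu$ with the stated marginal, \eqref{eq:budget} holds with equality and $R=0$. Take the sequence given by Theorem \ref{thm:main}. By \eqref{eq:en} and lower semicontinuity on open sets, for a.e.\ $t$,
\[
\limsup\tfrac12\|u_n(t)\|^2\le\tfrac12\|u_0\|^2-\mu(\T^3\times(0,t))=\tfrac12\|u(t)\|^2 .
\]
Hence $u_n(t)\to u(t)$ strongly for a.e.\ $t$, and so $u_n\to u$ in $L^2_{t,x}$.

(c) Suppose $u_n\to u$ in $L^3$. The pressures converge in $L^{3/2}$ by the Calder\'on--Zygmund inequality, and $f_n\cdot u_n\to0$ in $L^1$. Passing to the limit in the local energy identity, as in \cite{DR}, gives $D(u)=\lim\nu_n|\nabla u_n|^2\ge0$.

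Conversely, suppose \eqref{eq:lei} holds. Define $v$, $R^0$ and $D$ by \eqref{eq:moll}, with $R=0$ and $\mu=D(u)$. Let $e^0=\frac12\tr R^0$. Subtract the local energy balance of $v$ from the mollification of \eqref{eq:lei}. This shows that \eqref{eq:b2} holds for $(v,R^0,q,D)$, with
\[
q=\overline{(\tfrac12|u|^2+p)u}-\big(\tfrac12|v|^2+e^0+\bar p\big)v-R^0v .
\]
Since $u$ is continuous, $v\to u$ and $R^0\to0$ uniformly as $\ell\to0$, and $q\to0$ in $L^1$. Rescale by \eqref{eq:scale}, with $q$ scaling like $D$. For $\eps>0$, add $\frac23\eps(T+1-t)I$ to $R^0$ and add $\eps$ to $D$. This preserves \eqref{eq:b1} and \eqref{eq:b2}, and gives a balanced flow once $\ell$ is small. Apply Proposition \ref{prop:real}, and let $\ell\to0$ and then $\eps\to0$. A diagonal sequence converges to $u$ in $L^3$, its initial data converge strongly to $u_0$, and its forces tend to zero.
\end{proof}

\end{document}
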